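\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\def\a{\alpha} \def\om{\omega} \def\la{\lambda}

\begin{document}

\title[Contractive divisors and biharmonic Green functions]{Contractive divisors and weighted biharmonic Green functions via kernels with integral representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Green function of the clamped problem for $\Delta(1-|x|^2)^{-\a}\Delta$, $\a>-1$, in the unit ball of $\R^d$, $d\ge2$, is shown to be non-negative if and only if $\a\le1$. For each $0<p<\infty$, the same condition characterizes the Bergman spaces $A^p_\a$ in which every zero set has a contractive divisor. This settles the range $0<\a<1$ left open by the work of Hedenmalm and Shimorin. The proof uses a moment problem to represent the harmonic compensator by means of Poisson kernels, and it applies to every weight that is a Bernstein function of $1-|x|^2$.
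\end{abstract}

\maketitle

\section{Introduction and main results}

A radial weight is a continuous integrable function $\om:[0,1)\to[0,\infty)$ that is positive on $(0,1)$. We write $\om(x)=\om(|x|)$ and $\widehat\om(r)=\int_r^1\om(s)\,ds$. Let $dA$ be the normalized area measure on the unit disc $\D$, and let $\T=\partial\D$. Weights on $\D$ are normalized by $\int_\D\om\,dA=1$. For $0<p<\infty$, an analytic function $f$ in $\D$ belongs to the Bergman space $A^p_\om$ if
$$
\|f\|_{A^p_\om}^p=\int_\D|f|^p\om\,dA<\infty.
$$
The standard weight $(\a+1)(1-|z|^2)^\a$, $\a>-1$, gives the space $A^p_\a$.

A zero set of $A^p_\om$ is the sequence $Z$ of zeros, repeated according to multiplicity, of a non-trivial function in the space. A \emph{contractive divisor} for $Z$ is a function $G$ of norm one whose zero sequence is $Z$ and which satisfies
\begin{equation}\label{eq:contr}
\|f/G\|_{A^p_\om}\le\|f\|_{A^p_\om}\quad\text{for all $f\in A^p_\om$ vanishing on $Z$.}
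\end{equation}
Such functions take the place of Blaschke products. They were discovered by Hedenmalm \cite{H91} in $A^2_0$. Duren, Khavinson, Shapiro and Sundberg \cite{DKSS1,DKSS2} obtained them in $A^p_0$ for all $p$ by using the positivity of the biharmonic Green function.

The weighted form of that Green function makes sense in the unit ball $\B$ of $\R^d$ for each $d\ge2$. Let $\GG$ be the Green operator of $-\Delta$ in $\B$ with zero boundary values. Let $Q$ be the orthogonal projection of $L^2_\om=L^2(\B,\om\,dx)$ onto its harmonic functions. In the clamped problem
$$
\Delta(\om^{-1}\Delta u)=\psi\ \text{ in }\B,\qquad u=\partial_nu=0\ \text{ on }\Sph=\partial\B,
$$
the boundary conditions say that $u$ is a Green potential whose Laplacian annihilates harmonic functions. The solution operator is therefore defined by
$$
\Gamma_\om\psi=\GG\bigl(\om\,(I-Q)\GG\psi\bigr),\quad\psi\in C_c^\infty(\B),
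$$
also when $\om$ degenerates on $\Sph$; compare \cite{HJS}. The kernel of $\Gamma_\om$ is the Green function of $\Delta\om^{-1}\Delta$. We write $\Gamma_\om\ge0$ if it is non-negative, that is, if $\psi\ge0$ implies $\Gamma_\om\psi\ge0$.

For constant $\om$, the inequality $\Gamma_\om\ge0$ is due to Boggio \cite{Bo}. In the disc, Shimorin proved it for the standard weights with $-1<\a<0$ \cite{Sh97}, and then for radial logarithmically subharmonic weights \cite{Sh98}. Hedenmalm, Jakobsson and Shimorin \cite{HJS} replaced radiality by a mean value property. The standard weights with $\a>0$ are not logarithmically subharmonic, but Hedenmalm \cite{H93} treated $\a=1$ by an explicit computation. For $p=2$, contractive divisors exist when $-1<\a\le1$ \cite{H93,Sh94}, and may fail to exist when $\a>1$ \cite{HZ}. Lin, Xu and Yu \cite{LXY} recently showed that for $p=2$ and every $\a>1$ the natural candidates can even have extraneous zeros. For $0<\a\le1$ and general $p$, the absence of extraneous zeros, which is necessary for \eqref{eq:contr}, was studied by Weir \cite{W03}; see also \cite{HP}.

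These results leave two questions in the range $0<\a<1$. Is the Green function of $\Delta(1-|z|^2)^{-\a}\Delta$ non-negative? Does $A^p_\a$ have contractive divisors for every $p$? To the best of our knowledge both have remained open. Our main result answers them affirmatively.

\begin{theorem}\label{th:main}
Let $\a>-1$, $0<p<\infty$ and $d\ge2$. Then the following conditions are equivalent:
\begin{enumerate}
\item[\rm(i)] every zero set of $A^p_\a$ has a contractive divisor;
\item[\rm(ii)] every one-point set has a contractive divisor in $A^p_\a$;
\item[\rm(iii)] the Green function of $\Delta(1-|x|^2)^{-\a}\Delta$ in the unit ball of $\R^d$ is non-negative;
\item[\rm(iv)] $\a\le1$.
\end{enumerate}
\end{theorem}

The substance of Theorem~\ref{th:main} is the sufficiency of (iv), which follows from two results on general radial weights. Let $\LL$ be the class of positive non-decreasing functions $\ell$ on $(0,1)$ such that $\log\ell(r)$ is a convex function of $\log r$. In the plane these are the radial logarithmically subharmonic functions.

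\begin{theorem}\label{th:green}
Let $d\ge2$ and let $\om$ be a radial weight.
\begin{enumerate}
\item[\rm(i)] If either $\om\in\LL$, or
\begin{equation}\label{eq:class}
\om(r)=c+\int_r^1\ell(s)\,\frac{ds}{s},\quad0<r<1,
\end{equation}
for some $c\ge0$ and $\ell\in\LL$, then $\Gamma_\om\ge0$.
\item[\rm(ii)] If $\Gamma_\om\ge0$, then $\widehat\om(r)\gtrsim(1-r)^2$ for $0\le r<1$.
\end{enumerate}
\end{theorem}

The case $\om\in\LL$, $d=2$, is Shimorin's theorem \cite{Sh98}. The class \eqref{eq:class} consists of decreasing weights. It contains $f(1-r^2)$ for each non-constant Bernstein function $f$, that is, each non-constant $f\ge0$ with completely monotonic derivative. Indeed, $y\mapsto f(1-e^{-2y})$ is again a Bernstein function \cite[Chapter~3]{SSV}, so its derivative is positive, non-increasing and logarithmically convex.

Our approach to Theorem~\ref{th:green} comes from Pel\'aez, R\"atty\"a and Wick \cite{PRW}, whose work has a precursor in \cite{Sh02}. They use complete monotonicity and a moment problem to produce Bergman kernels that are superpositions of elementary kernels. Estimates for a kernel with no closed form are thus reduced to estimates for the elementary ones. We apply this idea to the harmonic compensators of the balls concentric with $\B$, whose coefficients are quotients of moments of $\om$. For the weights \eqref{eq:class} the elementary kernels change sign, but the moment problem also bounds the mass of the representing measure, and this bound suffices. The representation is proved in Section~\ref{Sec2}. In Section~\ref{Sec3} we combine it with Hadamard's variational method, used in this context in \cite{H94,HJS}, to prove Theorem~\ref{th:green}.

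The last of our main results shows that the two questions above are equivalent for every radial weight. A function $G\in A^p_\om$ is called inner if $v=|G|^p$ satisfies
\begin{equation}\label{eq:inner}
\int_\D v\,\om\,dA=1,\qquad\int_\D z^nv(z)\,\om(z)\,dA(z)=0,\quad n\ge1.
\end{equation}

\begin{theorem}\label{th:div}
Let $\om$ be a radial weight on $\D$. Then the following conditions are equivalent:
\begin{enumerate}
\item[\rm(i)] $\Gamma_\om\ge0$;
\item[\rm(ii)] for each $0<p<\infty$, every zero set of $A^p_\om$ has a contractive divisor;
\item[\rm(iii)] for each $0<p<\infty$, every one-point set has a contractive divisor in $A^p_\om$.
\end{enumerate}
If they hold, then the contractive divisor of a zero set is unique up to a unimodular factor, and $\|Gf\|_{A^p_\om}\ge\|f\|_{A^p_\om}$ for every inner $G\in A^p_\om$ and every $f\in H^\infty$.
\end{theorem}

The implication (i)$\Rightarrow$(ii) follows the scheme of \cite{DKSS1,DKSS2}. Since $\om$ need not be smooth up to the boundary, we give a complete proof in Section~\ref{Sec4}. Theorem~\ref{th:main} is deduced in Section~\ref{Sec5}.

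\section{Integral formula for the harmonic compensator}\label{Sec2}

We write $x=e^{-y}\xi$ with $y\ge0$ and $\xi\in\Sph$, and denote by $\sigma$ the normalized surface measure on $\Sph$. Put
$$
\la_n=n+\frac{d-2}{2},\quad n\ge0,\qquad w(y)=e^{-2y}\om(e^{-y}),
$$
so that $w\in L^1(0,\infty)$. For $\la,y\ge0$ and $a>0$, define
\begin{equation}\label{eq:H}
W_\la(y)=\int_0^\infty e^{-2\la t}w(y+t)\,dt,\qquad
H_\la(y,a)=e^{-\la a}\int_0^a\frac{W_\la(y+s)}{W_\la(y)}\,ds.
\end{equation}
Up to normalization, the numbers $H_{\la_n}(y,a)$ are the coefficients of the harmonic compensator, in the terminology of \cite{HJS}, of the ball of radius $e^{-y}$. Their role is explained by Lemma~\ref{le:E} below. Here we show that they are the eigenvalues of a non-negative kernel on $\Sph$.

For $m>0$ and $\xi,\eta\in\Sph$, let
$$
D_m=2\cosh m-2\,\xi\cdot\eta,\qquad P_m(\xi,\eta)=\frac{2\sinh m}{D_m^{d/2}},\qquad\dot P_m=\frac{\partial P_m}{\partial m}.
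$$
Thus $P_m$ is $e^{-\la_0m}$ times the Poisson kernel at the point $e^{-m}\xi$. Consequently, the integral operators on $(\Sph,\sigma)$ with kernels $P_m$ and $-\dot P_m$ multiply spherical harmonics of degree $n$ by $e^{-\la_nm}$ and $\la_ne^{-\la_nm}$, respectively. For each $a>0$, both kernels are bounded uniformly in $m\ge a$.

\begin{theorem}\label{th:kernel}
Let $\om$ be as in Theorem~\ref{th:green}{\rm(i)}, let $y,a>0$, and put $A=\int_0^ae^{-2s}\,ds$. Then the operator that multiplies spherical harmonics of degree $n$ by $H_{\la_n}(y,a)$ has a kernel $\HH_{y,a}$ of the following form, where $\mu$ is a finite positive measure on $[0,\infty)$. If $\om\in\LL$, then
\begin{equation}\label{eq:rep1}
\HH_{y,a}=\int P_{a+t}\,d\mu(t).
\end{equation}
If $\om$ is given by \eqref{eq:class}, then
\begin{equation}\label{eq:rep2}
\HH_{y,a}=AP_a+\int\bigl(P_{a+t}-\dot P_{a+t}\bigr)\,d\mu(t),\qquad\mu([0,\infty))\le aA.
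\end{equation}
In both cases $\HH_{y,a}\ge0$.
\end{theorem}

We use two standard facts \cite[Theorem~1.4 and Corollary~1.6]{SSV}. A function on $(0,\infty)$ is completely monotonic if and only if it is the Laplace transform of a positive measure on $[0,\infty)$. These functions form a convex cone that is closed under pointwise convergence to a finite limit.

The next lemma solves the moment problem behind Theorem~\ref{th:kernel}. The induction in its proof is a variant of Kaluza's argument \cite{Ka}, and the quotient in question is familiar from renewal theory as the Laplace transform of an overshoot distribution.

\begin{lemma}\label{le:moment}
Let $\phi:[0,\infty)\to(0,\infty)$ be continuous, non-increasing and logarithmically convex. Let $c\ge0$ and $\tau>0$. Then
$$
R_\tau(x)=\frac{\int_0^\infty e^{-xt}\phi(\tau+t)\,dt}{c+\int_0^\infty e^{-xt}\phi(t)\,dt},\quad x>0,
$$
is completely monotonic, and $R_\tau\le1$.
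\end{lemma}

\begin{proof}
The bound holds because $\phi$ is non-increasing. Let $N\ge1$ and $h=\tau/N$, and put $a_0=c+h\phi(0)$ and $a_k=h\phi(kh)$ for $k\ge1$. The ratios $a_{k+1}/a_k$ are non-decreasing in $k\ge0$. Define $b_0,b_1,\ldots$ by
$$
a_{N+n}=\sum_{k=0}^nb_ka_{n-k},\quad n\ge0.
$$
Then $b_0>0$. If $b_0,\ldots,b_n\ge0$ and $q=a_{N+n+1}/a_{N+n}$, then
$$
a_0b_{n+1}=qa_{N+n}-\sum_{k=0}^nb_ka_{n+1-k}=\sum_{k=0}^nb_k\,(qa_{n-k}-a_{n+1-k})\ge0.
$$
Hence all $b_k$ are non-negative, and
$$
\frac{\sum_{k\ge0}a_{N+k}e^{-xkh}}{\sum_{k\ge0}a_ke^{-xkh}}=\sum_{k\ge0}b_ke^{-xkh}
$$
is completely monotonic. Apart from the term $c$, the sums on the left are Riemann sums of monotone integrable functions. The quotient therefore tends to $R_\tau(x)$ as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:kernel}]
Assume first that $\om\in\LL$. Apply Lemma~\ref{le:moment} with $\phi(t)=\om(e^{-y-t})$ and the constant $0$. Then $W_\la(y+s)/W_\la(y)=e^{-2s}R_s(2\la+2)$, and so
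$$
H_\la(y,a)=e^{-\la a}M(\la),\qquad M(\la)=\int_0^ae^{-2s}R_s(2\la+2)\,ds.
$$
Since $R_s(x)$ is continuous in $s$, the function $M$ is a pointwise limit of Riemann sums, and hence it is completely monotonic. It is also continuous at $0$. Thus $M(\la)=\int e^{-\la t}\,d\mu(t)$ for $\la\ge0$, where $\mu$ is positive and has mass $M(0)$. This gives \eqref{eq:rep1}, which is clearly non-negative.

Assume now \eqref{eq:class}. Apply Lemma~\ref{le:moment} with $\phi(t)=\ell(e^{-y-t})$ and the constant $\om(e^{-y})$. Note that $\phi$ is the derivative of $t\mapsto\om(e^{-y-t})$. Put $x=2\la+2$ and
$$
L(s)=\int_0^\infty e^{-xt}\om(e^{-y-s-t})\,dt=e^{2(y+s)}W_\la(y+s).
$$
Integration by parts and Fubini's theorem give
$$
xL(0)=\om(e^{-y})+\int_0^\infty e^{-xt}\phi(t)\,dt,\qquad
L(s)-L(0)=\int_0^s\!\!\int_0^\infty e^{-xt}\phi(\tau+t)\,dt\,d\tau.
$$
Therefore
$$
\frac{W_\la(y+s)}{W_\la(y)}=e^{-2s}\left(1+x\int_0^sR_\tau(x)\,d\tau\right).
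$$
Integrating over $0<s<a$, we obtain $H_\la(y,a)=e^{-\la a}\bigl(A+(\la+1)M(\la)\bigr)$, where now
$$
M(\la)=2\int_0^aR_\tau(2\la+2)\left(\int_\tau^ae^{-2s}\,ds\right)d\tau.
$$
As before, $M$ is the Laplace transform of a positive measure $\mu$, and the formula in \eqref{eq:rep2} follows. Since $R_\tau\le1$ and $e^{-2s}$ is decreasing,
$$
\mu([0,\infty))=M(0)\le2\int_0^ase^{-2s}\,ds\le a\int_0^ae^{-2s}\,ds=aA.
$$

It remains to determine the sign. Since $D_m\le2(\cosh m+1)$ and $d\ge2$, we have $d\sinh^2m/D_m\ge\cosh m-1$. Hence
$$
\dot P_m=\frac{2}{D_m^{d/2}}\left(\cosh m-\frac{d\sinh^2m}{D_m}\right)\le\frac{2}{D_m^{d/2}}\le\frac{2}{D_a^{d/2}},\quad m\ge a.
$$
Discarding the positive term $P_{a+t}$ in \eqref{eq:rep2} and using the bound for the mass of $\mu$, we conclude that
$$
\HH_{y,a}\ge\frac{2A(\sinh a-a)}{D_a^{d/2}}>0.
$$
This finishes the proof.
\end{proof}

\section{Generalization of the result of Boggio}\label{Sec3}

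All functions in this section are real-valued, and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2_\om$, with $dx$ normalized as $r^{d-1}dr\,d\sigma$. We begin by restating the positivity of the Green function.

\begin{lemma}\label{le:form}
Let $\om$ be a radial weight. Then $\Gamma_\om\ge0$ if and only if
\begin{equation}\label{eq:form}
\langle u-Qu,v\rangle\ge0
\end{equation}
for all $u,v\in C(\overline\B)$ that are subharmonic in $\B$. It suffices to verify \eqref{eq:form} for subharmonic $u,v\in C^\infty(\overline\B)$.
\end{lemma}

\begin{proof}
By Fubini's theorem,
\begin{equation}\label{eq:fub}
\int_\B\psi_2\,\Gamma_\om\psi_1\,dx=\langle(I-Q)\GG\psi_1,\GG\psi_2\rangle,\quad\psi_1,\psi_2\in C_c^\infty(\B).
\end{equation}
Thus $\Gamma_\om\ge0$ means that \eqref{eq:form} holds for the functions $-\GG\psi$ with $0\le\psi\in C_c^\infty(\B)$. These are subharmonic and belong to $C^\infty(\overline\B)$. The form in \eqref{eq:form} is continuous in the uniform norm, and it does not change when bounded harmonic functions are added to $u$ and $v$. Finally, each subharmonic $u\in C(\overline\B)$ is a uniform limit of functions $h-\GG\psi$, with $h$ bounded and harmonic and $0\le\psi\in C_c^\infty(\B)$. To see this, dilate $u$, mollify it, and cut off its Laplacian near $\Sph$.
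\end{proof}

For $u\in C(\overline\B)$, put $U(y,\xi)=e^{-\la_0y}u(e^{-y}\xi)$, and let $V$ correspond to $v$ in the same way. Let $Y$ run through an orthonormal basis of $L^2(\sigma)$ consisting of spherical harmonics. We write $\la=\la_n$ when $Y$ has degree $n$, and $U_Y(y)=\int_\Sph U(y,\xi)Y(\xi)\,d\sigma(\xi)$. Then
$$
\langle u,v\rangle=\sum_Y\int_0^\infty U_YV_Y\,w\,dy.
$$
The harmonic polynomials $|x|^nY(x/|x|)$ correspond to $e^{-\la y}Y(\xi)$, and they form an orthogonal basis for the range of $Q$. Define
\begin{equation}\label{eq:E}
E_Yu(y)=U_Y(y)-\frac1{W_\la(y)}\int_0^\infty e^{-\la t}U_Y(y+t)\,w(y+t)\,dt,\quad y\ge0.
\end{equation}
These coefficients describe the error, on the sphere of radius $e^{-y}$, of the best harmonic approximation of $u$ in the ball of that radius. The following identity is a form of Hadamard's variational formula.

\begin{lemma}\label{le:had}
Let $\om$ be a radial weight and $u,v\in C(\overline\B)$. Then $Eu(y)=\sum_YE_Yu(y)\,Y$ belongs to $L^2(\sigma)$ for almost every $y>0$, and
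$$
\langle u-Qu,v\rangle=\int_0^\infty\left(\int_\Sph Eu(y)\,Ev(y)\,d\sigma\right)w(y)\,dy.
$$
\end{lemma}

\begin{proof}
Fix $Y$, and put
$$
I_u(y)=\int_y^\infty e^{-\la s}U_Y(s)w(s)\,ds,\qquad J(y)=\int_y^\infty e^{-2\la s}w(s)\,ds.
$$
Then $E_Yu=U_Y-e^{-\la y}I_u/J$, and differentiation gives
$$
\frac{d}{dy}\left(\int_y^\infty U_YV_Y\,w\,ds-\frac{I_u(y)I_v(y)}{J(y)}\right)=-E_Yu(y)\,E_Yv(y)\,w(y).
$$
By the Cauchy--Schwarz inequality, the expression in parentheses tends to zero as $y\to\infty$. Hence
$$
\int_0^\infty U_YV_Y\,w\,dy-\frac{I_u(0)I_v(0)}{J(0)}=\int_0^\infty E_Yu\,E_Yv\,w\,dy.
$$
The sum over $Y$ of the left-hand side is $\langle u-Qu,v\rangle$. The case $u=v$ shows that $\sum_Y\int_0^\infty(E_Yu)^2w\,dy<\infty$. This proves the first assertion and justifies summing under the integral sign.
\end{proof}

\begin{lemma}\label{le:E}
Let $\om$ be a radial weight, $u\in C^\infty(\overline\B)$ and $g(y,\xi)=e^{-(\la_0+2)y}(\Delta u)(e^{-y}\xi)$. Then
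$$
E_Yu(y)=\int_0^\infty H_\la(y,a)\,g_Y(y+a)\,da,\quad y\ge0.
$$
\end{lemma}

\begin{proof}
Writing the Laplacian in polar coordinates, we get $U_Y''-\la^2U_Y=g_Y$. Thus $h=U_Y'+\la U_Y$ satisfies $h'-\la h=g_Y$. Since $u$ is smooth at the origin, $h(y)=nU_Y(y)+O(e^{-y})$ as $y\to\infty$, and $U_Y(y)=O(e^{-y})$ if $n\ge1$. Hence $h(y)\to0$, and therefore
$$
h(y+s)=-\int_s^\infty e^{-\la(a-s)}g_Y(y+a)\,da.
$$
Moreover,
$$
U_Y(y+t)-e^{-\la t}U_Y(y)=\int_0^te^{-\la(t-s)}h(y+s)\,ds.
$$
Substituting these formulas into \eqref{eq:E} yields
$$
W_\la(y)E_Yu(y)=\iiint_{0<s<\min\{t,a\}}e^{-2\la(t-s)}w(y+t)\,e^{-\la a}g_Y(y+a)\,dt\,ds\,da.
$$
The integral converges absolutely, because $w\in L^1(0,\infty)$ and $g_Y(y)=O(e^{-2y})$. The integration in $t$ produces $W_\la(y+s)$, and the assertion follows from \eqref{eq:H}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:green}]
(i) Let $u\in C^\infty(\overline\B)$ be subharmonic, so that $g\ge0$. Let $y>0$ be such that $Eu(y)\in L^2(\sigma)$, and let $q\ge0$ be a finite sum of spherical harmonics. By Lemma~\ref{le:E} and Theorem~\ref{th:kernel},
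$$
\int_\Sph Eu(y)\,q\,d\sigma=\int_0^\infty\left(\int_\Sph\int_\Sph\HH_{y,a}(\xi,\eta)\,q(\eta)\,g(y+a,\xi)\,d\sigma(\eta)\,d\sigma(\xi)\right)da\ge0.
$$
Such functions $q$ are dense among the non-negative functions in $L^2(\sigma)$, and so $Eu(y)\ge0$. The same applies to any subharmonic $v\in C^\infty(\overline\B)$. Lemma~\ref{le:had} now gives \eqref{eq:form}, and $\Gamma_\om\ge0$ by Lemma~\ref{le:form}.

(ii) Let $0\le\chi\in C_c^\infty(0,\infty)$, and let $u=-\GG\psi$, where $\psi\ge0$ is chosen so that $g(y,\xi)=\chi(y)(1-\xi_1)$. Only the spherical harmonics $1$ and $\xi_1$ occur in $u$. Hence $Qu$ is affine and $u-Qu\in C(\overline\B)$. With $e_1=(1,0,\ldots,0)$, Lemma~\ref{le:E} for $y=0$ gives
$$
(u-Qu)(e_1)=\int_0^\infty\chi(a)\bigl(H_{\la_0}(0,a)-H_{\la_1}(0,a)\bigr)\,da.
$$
Apply \eqref{eq:form} with $v(x)=e^{Nx_1}$. The probability measures proportional to $v\om\,dx$ concentrate at $e_1$ as $N\to\infty$, and thus $(u-Qu)(e_1)\ge0$. Since $\chi$ is arbitrary,
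\begin{equation}\label{eq:order}
H_{\la_1}(0,a)\le H_{\la_0}(0,a),\quad a>0.
\end{equation}
Put $\varepsilon(a)=\int_0^aw(t)\,dt$ and
$$
S_\la(a)=e^{-\la a}\int_0^ae^{2\la s}\,ds=a\left(1+\frac{\la^2a^2}6+O(a^4)\right),\quad a\to0.
$$
From $W_\la(s)=e^{2\la s}\bigl(W_\la(0)-\int_0^se^{-2\la t}w(t)\,dt\bigr)$ we get
$$
\left(1-\frac{\varepsilon(a)}{W_\la(0)}\right)S_\la(a)\le H_\la(0,a)\le S_\la(a).
$$
Together with \eqref{eq:order}, this yields
$$
\frac{\varepsilon(a)}{W_{\la_1}(0)}\ge1-\frac{S_{\la_0}(a)}{S_{\la_1}(a)}=\frac{d-1}6\,a^2+O(a^4),\quad a\to0.
$$
Since $\varepsilon(a)\le\widehat\om(e^{-a})$, the assertion follows.
\end{proof}

\section{Contractive divisors}\label{Sec4}

In this section $d=2$, and $\|\cdot\|$ is the norm of $A^p_\om$. We use the following elementary properties of radial weights. Bounded subsets of $A^p_\om$ are normal families. The dilations $f_\rho(z)=f(\rho z)$ converge to $f$ in norm as $\rho\to1^-$, so polynomials are dense. Finally, $|f(0)|\le\|f\|$, with equality only for constants. In particular, if $G$ is a contractive divisor for $Z$, then
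\begin{equation}\label{eq:extr}
|(f/G)(0)|\le\|f/G\|\le\|f\|
\end{equation}
for all $f\in A^p_\om$ vanishing on $Z$.

\begin{lemma}\label{le:exp}
Assume that $\Gamma_\om\ge0$, and let $v\in C(\overline\D)$ be subharmonic and satisfy \eqref{eq:inner}. Then
$$
\int_\D uv\,\om\,dA\ge\int_\D u\,\om\,dA
$$
for all subharmonic $u\in C(\overline\D)$. Moreover, $v\ge1$ on $\T$.
\end{lemma}

\begin{proof}
Condition \eqref{eq:inner} says that $Qv=1$, so the inequality is a case of \eqref{eq:form}. For $\zeta\in\T$, take $u(z)=|e^{N\overline\zeta z}|$, divide by $\int_\D u\,\om\,dA$ and let $N\to\infty$. This gives $v(\zeta)\ge1$.
\end{proof}

Let $B$ be a finite Blaschke product, and fix $r_0<1$ such that its zeros lie in $|z|<r_0$. For $s\ge0$, define the operator $T_s$ on $A^2_\om$ by
$$
\langle T_sf,g\rangle_{A^2_\om}=\int_\D f\overline g\,|B|^s\om\,dA.
$$
Since integral means increase, the norm of $A^2_\om$ is controlled by the integral over $r_0<|z|<1$. Hence $T_s$ is invertible, with bounds that are uniform for bounded $s$. Moreover, $T_0=I$, and $s\mapsto T_s$ is continuous in the operator norm. This follows from uniform convergence of the symbols on the annulus and dominated convergence on the disc $|z|\le r_0$. Put $K_s=T_s^{-1}1$. Then
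\begin{equation}\label{eq:K}
\int_\D f\,\overline{K_s}\,|B|^s\om\,dA=f(0),\quad f\in A^2_\om.
\end{equation}
Taking $f=z^nK_s$, we see that $K_s(0)>0$ and that the subharmonic function
$$
v_s=\frac{|B|^s|K_s|^2}{K_s(0)}
$$
satisfies \eqref{eq:inner}.

\begin{lemma}\label{le:zerofree}
If $\Gamma_\om\ge0$ and $0<p<\infty$, then $K_p$ is continuous and zero-free on $\overline\D$.
\end{lemma}

\begin{proof}
Let $\mathcal R_\theta f(z)=f(e^{i\theta}z)$ and $T_{s,\theta}=\mathcal R_\theta T_s\mathcal R_{-\theta}$. Then
\begin{align*}
\langle T_{s,\theta}f,g\rangle_{A^2_\om}
&=\int_{|z|<r_0}f(e^{-i\theta}z)\overline{g(e^{-i\theta}z)}\,|B(z)|^s\om(z)\,dA(z)\\
&\quad+\int_{r_0<|z|<1}f(z)\overline{g(z)}\,|B(e^{i\theta}z)|^s\om(z)\,dA(z).
\end{align*}
We apply Cauchy's estimates in the first integral, and the smoothness of $|B|^s$ on the closed annulus in the second. They show that $\theta\mapsto T_{s,\theta}$ is $C^\infty$ in the operator norm, with each derivative bounded uniformly for $0\le s\le p$. The same is then true of $T_{s,\theta}^{-1}$, and hence of $\mathcal R_\theta K_s=T_{s,\theta}^{-1}1$ as a function with values in $A^2_\om$.

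Differentiating three times, we find that the Taylor coefficients of $K_s$ satisfy $n^3|\widehat{K_s}(n)|\,\|z^n\|_{A^2_\om}\lesssim1$. By Theorem~\ref{th:green}(ii),
\begin{equation}\label{eq:mom}
\|z^n\|_{A^2_\om}^2\gtrsim\widehat\om\left(1-\frac1{n+2}\right)\gtrsim\frac1{(n+1)^2}.
\end{equation}
Thus $|\widehat{K_s}(n)|\lesssim(n+1)^{-2}$ uniformly for $0\le s\le p$. Each coefficient is continuous in $s$, so $s\mapsto K_s$ is a continuous path in the disc algebra.

Lemma~\ref{le:exp}, applied to $v_s$, shows that no $K_s$ vanishes on $\T$. Since $K_0=1$, the argument principle shows that $K_p$ has no zeros in $\D$.
\end{proof}

For $b\in\D$, write $B_b(z)=(b-z)/(1-\overline bz)$. The next lemma does not assume $\Gamma_\om\ge0$.

\begin{lemma}\label{le:one}
Let $G$ be a contractive divisor for $\{b\}$ in $A^p_\om$, and let $B=B_b$. Then $|G|^p=v_p$, and $|K_p|^2\ge K_p(0)$ in $\D$.
\end{lemma}

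\begin{proof}
For all $f\in A^p_\om$ we have $\|fB/G\|\le\|fB\|\le\|f\|$. By iteration, $\|(B/G)^n\|\le1$ for all $n$, and so $|B/G|\le1$. Hence $k=(G/B)^{p/2}$ satisfies $|k|\ge1$. Also $\int_\D|k|^2|B|^p\om\,dA=1$, and thus $k\in A^2_\om$.

Let $q$ be a polynomial with $q(0)=0$. For small complex $\varepsilon$ the function $k+\varepsilon q$ is zero-free, and \eqref{eq:extr} with $f=B(k+\varepsilon q)^{2/p}$ gives
$$
\int_\D|k+\varepsilon q|^2|B|^p\om\,dA\ge1.
$$
It follows that $\langle T_pk,q\rangle_{A^2_\om}=0$. Therefore $T_pk$ is constant, and $k$ is a multiple of $K_p$. The normalization of $k$ forces $|k|^2=|K_p|^2/K_p(0)$, which proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:div}]
Assume (i). Let first $Z$ be finite, and let $B$ be its Blaschke product. By Lemma~\ref{le:zerofree}, the function $G=BK_p^{2/p}/K_p(0)^{1/p}$ is continuous on $\overline\D$ and vanishes precisely on $Z$. Since $|G|^p=v_p$, it has norm one. If $f\in A^p_\om$ vanishes on $Z$, then $h=f/G\in A^p_\om$. Lemma~\ref{le:exp} with $u=|h_\rho|^p$ gives $\|h_\rho\|\le\|Gh_\rho\|$, and \eqref{eq:contr} follows on letting $\rho\to1^-$.

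Let next $Z$ be the infinite zero sequence of $f_0\in A^p_\om$, and let $G_n$ be the divisor just constructed for its first $n$ points. A subsequence converges locally uniformly to a function $G$ that vanishes on $Z$ and satisfies $\|G\|\le1$. If $f\in A^p_\om$ vanishes on $Z$, then $\|f/G_n\|\le\|f\|$. Passing to a further subsequence and using Fatou's lemma, we get $f=Gh$ with $h$ analytic and $\|h\|\le\|f\|$. The choice $f=f_0$ shows that the zero sequence of $G$ is exactly $Z$, and the choice $f=G$ shows that $\|G\|\ge1$. Thus (ii) holds, and (ii) obviously implies (iii).

Assume (iii). Fix $b,b'\in\D$, and take $B=B_b$ and $r_0>\max\{|b|,|b'|\}$. As $p\to0^+$, we have $(|B|^p-1)/p\to\log|B|$ uniformly on the annulus $r_0<|z|<1$ and in $L^2_\om$ on the disc $|z|\le r_0$. The same holds for $B_{b'}$. Hence $(T_p-I)/p$ converges in the operator norm, and $K_p=1+pk+o(p)$ in $A^2_\om$ for some $k\in A^2_\om$ with $k(0)$ real. Consequently,
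$$
\frac{v_p-1}p\longrightarrow v=\log|B_b|+2\operatorname{Re}k-k(0)
$$
in $L^1_\om$ on the annulus and in $L^2_\om$ on the smaller disc. By \eqref{eq:inner}, the function $v\in L^2_\om$ is orthogonal to all harmonic polynomials, and so $v=(I-Q)\log|B_b|$. Lemma~\ref{le:one} and \eqref{eq:contr} with $f=GB_{b'}$ give $\int_\D(v_p-1)|B_{b'}|^p\om\,dA\ge0$. Since $v_p-1$ has mean zero, this reads
$$
\int_\D\frac{v_p-1}p\cdot\frac{|B_{b'}|^p-1}p\,\om\,dA\ge0.
$$
In the limit, $\langle(I-Q)\log|B_b|,\log|B_{b'}|\rangle\ge0$. The kernel of $\GG$ is a positive multiple of $-\log|B_b(z)|$. Integrating against $\psi_1(b)\psi_2(b')$, where $\psi_1,\psi_2\ge0$, and using \eqref{eq:fub}, we obtain (i).

If $G_1$ and $G_2$ are contractive divisors for the same set, then \eqref{eq:extr}, applied to both, gives $|(G_1/G_2)(0)|=\|G_1/G_2\|=1$. Hence $G_1/G_2$ is a unimodular constant.

Finally, assume (i), and let $G$ be inner. Let $f$ be analytic in a neighbourhood of $\overline\D$, and put $u=(|f|^2+\varepsilon)^{p/2}$ with $\varepsilon>0$. Then $u\in C^\infty(\overline\D)$ is subharmonic, and its Fourier coefficients on the circles $|z|=r$ decay faster than any power, uniformly in $r$. By \eqref{eq:mom}, the series of $Qu$ therefore converges uniformly on $\overline\D$. Apply \eqref{eq:form} with $v=|G_\rho|^p$, let $\rho\to1^-$ and use \eqref{eq:inner} to get
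$$
\int_\D u|G|^p\om\,dA\ge\int_\D(Qu)|G|^p\om\,dA=Qu(0)=\int_\D u\,\om\,dA.
$$
Letting $\varepsilon\to0$ gives $\|Gf\|\ge\|f\|$. The case $f\in H^\infty$ follows by dilation and dominated convergence.
\end{proof}

\section{The standard weights}\label{Sec5}

It remains to exclude contractive divisors when $\a>1$, for each fixed $p$. For $p=2$ this is due to Hedenmalm and Zhu \cite{HZ}. Hypergeometric formulas for one-point extremal functions, such as the one below, are known; see \cite{W02}. The last step of the proof is an analytic form of the Tait--Kneser theorem on nested osculating circles.

\begin{lemma}\label{le:fail}
Let $\a>1$ and $0<p<\infty$. If $b\in(0,1)$ is sufficiently close to $1$, then $\{b\}$ has no contractive divisor in $A^p_\a$.
\end{lemma}

\begin{proof}
Let $\om$ be the standard weight. Put $c=p/2$ and
$$
F(z)=C\int_0^1t^{c-1}(1-tz)^{\a+1}\,dt,\qquad C=\frac{\Gamma(c+\a+2)}{\Gamma(c)\Gamma(\a+2)}.
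$$
Then $F\in C^1(\overline\D)$, $F>0$ on $[-1,1]$ and $F(1)=1$. Integration by parts gives
\begin{equation}\label{eq:ode}
zF'(z)+cF(z)=C(1-z)^{\a+1}.
\end{equation}
By Euler's transformation for the hypergeometric function, or by comparing coefficients in \eqref{eq:ode},
$$
\frac{F(z)}{(1-z)^{\a+2}}=\sum_{n=0}^\infty\frac{\Gamma(n+c+\a+2)}{\Gamma(\a+2)\Gamma(n+c+1)}\,z^n
=\sum_{n=0}^\infty\frac{z^n}{\int_\D|\zeta|^{2n+p}\om(\zeta)\,dA(\zeta)}.
$$
Thus $F(b\zeta)(1-b\zeta)^{-\a-2}$ is the reproducing kernel at $b$ for the weight $|\zeta|^p\om(\zeta)$. For $f\in A^2_\a$, the substitution $z=B_b(\zeta)$ therefore gives
$$
\int_\D f\,\overline{F(bB_b)}\,|B_b|^p\om\,dA
=\int_\D\frac{(1-b^2)^{\a+2}f(B_b(\zeta))}{(1-b\zeta)^{\a+2}}\,
\overline{\left(\frac{F(b\zeta)}{(1-b\zeta)^{\a+2}}\right)}|\zeta|^p\om(\zeta)\,dA(\zeta)=f(0).
$$
By \eqref{eq:K}, we have $K_p=F(bB_b)$ when $B=B_b$.

Suppose that contractive divisors exist for a sequence of points $b\to1^-$. Lemma~\ref{le:one} gives $|F(b\zeta)|^2\ge F(b^2)$ for all $\zeta\in\D$. In the limit,
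\begin{equation}\label{eq:F}
|F|\ge1\quad\text{on }\overline\D.
\end{equation}
In particular, $F$ has a continuous argument on $\overline\D$ that vanishes on $[-1,1]$.

Consider the curve $f(\theta)=e^{ic\theta}F(e^{i\theta})$, $0\le\theta\le\pi$. Its argument $\beta(\theta)=c\theta+\arg F(e^{i\theta})$ satisfies $\beta(0)=0$ and $\beta(\pi)=c\pi$. By \eqref{eq:ode}, $f'=C\varrho e^{i\gamma}$, where
$$
\varrho(\theta)=\left(2\sin\frac\theta2\right)^{\a+1},\qquad\gamma(\theta)=\kappa\theta-\frac{\a\pi}2,\qquad\kappa=c+\frac{\a+1}2.
$$
The function $\beta-\gamma$ equals $\a\pi/2>\pi/2$ at $0$, and $-\pi/2$ at $\pi$. Hence it equals $\pi/2$ at some $\theta_0\in(0,\pi)$. Since $f(0)=1$, $\varrho(0)=0$ and $\varrho'>0$ on $(0,\pi)$, an integration by parts gives
\begin{align*}
|f(\theta_0)|=\operatorname{Im}\bigl(e^{-i\gamma(\theta_0)}f(\theta_0)\bigr)
&=-\sin\gamma(\theta_0)-C\int_0^{\theta_0}\varrho(t)\sin\bigl(\kappa(\theta_0-t)\bigr)\,dt\\
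&\le1-\frac C\kappa\int_0^{\theta_0}\varrho'(t)\Bigl(1-\cos\bigl(\kappa(\theta_0-t)\bigr)\Bigr)\,dt<1.
\end{align*}
This contradicts \eqref{eq:F}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The function $-\log(1-r^2)=\sum_{k\ge1}r^{2k}/k$ is increasing and convex in $\log r$. Hence $(1-r^2)^\a\in\LL$ for $-1<\a\le0$. For $0<\a\le1$, the weight $(1-r^2)^\a$ has the form \eqref{eq:class} with $c=0$ and
$$
\ell(r)=2\a r^2(1-r^2)^{\a-1}\in\LL.
$$
Thus (iv) implies (iii) in every dimension by Theorem~\ref{th:green}(i). Conversely, $\widehat\om(r)\asymp(1-r)^{\a+1}$ for the standard weight, so (iii) implies (iv) by Theorem~\ref{th:green}(ii). The case $d=2$ and Theorem~\ref{th:div} show that (iv) implies (i). Clearly (i) implies (ii), and (ii) implies (iv) by Lemma~\ref{le:fail}.
\end{proof}

\end{document}
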